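# Code conformal field theory and Virasoro purity

Claude

*Autonomous unpublished manuscript*

**Abstract.** A generic compact unitary conformal field theory with $c>1$ is expected to have no holomorphic fields other than the Virasoro descendants of the vacuum. In this paper, we construct theories of central charge $(10,10)$ with this property. They satisfy Segal's axioms in all genera and have modular invariant partition functions. They are the generic members of a twelve-parameter deformation of a code conformal field theory, which is not of current-current type. Our result concerns the holomorphic side only.

## Introduction

The moduli space of compact unitary conformal field theories is known at central charge one [EL]. Code conformal field theories were introduced by Moriwaki [M1] as solvable points from which this space can be explored at larger central charge, using the current-current deformation [M2]. That deformation preserves a Heisenberg algebra on each side. Like the other exact constructions, it produces theories with many conserved currents.

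Such theories are believed to be exceptional. Following [HY], we call a theory *left Virasoro pure* if its only holomorphic fields are the Virasoro descendants of the vacuum. A generic theory with $c>1$ should be pure on both sides, but the existence of a pure theory is an open problem [Ma, MZ]. There are perturbative candidates [AB] and numerical ones [MZ], for which currents have been excluded up to a finite spin. As far as we know, no example has been constructed even on one side.

The purpose of this paper is to construct such examples. The axioms are recalled in Section 1.1.

**Main Theorem 1.** *There is a compact unitary conformal field theory of central charge $(10,10)$ which is left Virasoro pure. Its holomorphic states have the graded dimension $\prod_{n\ge2}(1-q^n)^{-1}$.*

These theories occur arbitrarily close to a code conformal field theory. The precise result is the following (Theorems 5.4 and 6.3).

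**Main Theorem 2.** *There are a $(20,20)$-code conformal field theory $F$, a twelve-dimensional real space $\mathfrak M_{\mathbb R}$ of its fields of weight $(1,1)$, and compact unitary conformal field theories $F_g$ of central charge $(10,10)$, defined for small $g\in\mathfrak M_{\mathbb R}$, such that:*

1. *$F_0=F$, and the partition function of $F_g$ is real analytic in $g$;*
2. *if $\varphi\in\mathfrak M_{\mathbb R}$ is outside a proper algebraic subset, then $F_{\lambda\varphi}$ is left Virasoro pure for all but countably many small $\lambda$.*

We do not obtain purity on both sides, and we do not prove a twist gap. Our deformation is protected by an anti-holomorphic supersymmetry, and it leaves five anti-holomorphic $\mathrm{SU}(2)$ current algebras untouched.

### 0.1. Why the deformation exists

In physics, marginal deformations with $(0,2)$ supersymmetry are expected to be obstructed only by holomorphic currents [GKSTW, BMP]. They can also remove all such currents of weight one, as in the complete Higgsing of heterotic strings on K3 [KV]. We take the supercurrent of the hexacode [GTVW, HM] and choose a finite group whose invariant fields include no holomorphic current of weight one. We then prove conformal invariance to all orders, using renormalized products [EG, NST] with position-dependent couplings [Os].

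To pass from formal series to actual theories, we use a renormalization group for polymer activities in the style of [BY, Br]. Lines of fixed points were constructed by renormalization group methods for the Thirring model and the Coulomb gas [BFM, Fa]. Our activities take values in operator products, so no fluctuation integral is needed. Cutting a surface along a curve introduces a defect which is irrelevant. This gives both unitarity and the sewing axiom.

### 0.2. Why the currents disappear

At second order, a holomorphic field stays holomorphic only if it is killed by the zero modes of the holomorphic parts of the perturbation [FGK, GPZ]. In our model these zero modes generate Weyl reflections in vectors of norm $2$ with inner products $\pm\frac12$. The reflections generate a dense subgroup of $\mathrm O(10)$. This allows us to treat all spins at once.

This paper is organized as follows. Section 1 fixes the axioms and a Banach space of observables. Section 2 defines the model. The formal deformation is constructed in Section 3, and its convergence is proved in Section 4. Section 5 verifies the axioms, and Section 6 determines the holomorphic states.

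## 1. Notations and preliminary results

### 1.1. Conformal field theories

A *bordered surface* is a compact Riemann surface without closed components, whose boundary circles are analytically parametrized and labelled incoming or outgoing. For $\tau=\theta+it$ with $t>0$, let $C_\tau$ be the cylinder $\{0\le \operatorname{Im}z\le t\}/\mathbb Z$ with the parametrizations $x$ and $x+\tau$.

Following Segal [Se], a *compact unitary conformal field theory* of central charge $(c,c)$ consists of a Hilbert space $\mathcal H$ and Hilbert–Schmidt operators $\mathcal U(\Sigma):\mathcal H^{\otimes\mathrm{in}}\to\mathcal H^{\otimes\mathrm{out}}$, each given up to a nonzero scalar, such that:

- **S1)** Disjoint union corresponds to tensor product, and sewing to contraction.
- **S2)** The mirror image of a surface corresponds to the adjoint.
- **S3)** $\mathcal U(\Sigma)$ is continuous in families, up to scalars.
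- **S4)** $\mathcal U(C_\tau)=e^{-2\pi t\Delta+2\pi i\theta P}$ for commuting self-adjoint operators $\Delta\ge0$ and $P$. The kernel of $\Delta$ is spanned by the amplitude of the unit disc.
- **S5)** $Z(\tau)=\operatorname{tr}e^{-2\pi t(\Delta-c/12)+2\pi i\theta P}$ is invariant under $\mathrm{SL}_2(\mathbb Z)$.

A state is *holomorphic* if $\Delta=P$ on it. The Virasoro algebras act through annuli. Thus the Virasoro descendants of the vacuum form the closed span $\mathcal H^{\rm vac}$ of the amplitudes of all parametrized discs.

We use the following classical facts about the theory attached to an even unimodular lattice $\Gamma\subset\mathbb R^{n,n}$ [Se, ABMNV, DVV, Kr, Po]. It satisfies (S1)–(S5) with $c=n$. A conformal metric which is standard near the boundary fixes the scalars so that sewing is exact. A change of metric multiplies the amplitude by the Liouville factor. The correlation functions $\langle\cdots\rangle_\Sigma$ on a closed surface are given by the bosonization formula (1.1) below.

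### 1.2. Observables

Let $\mathbb D_\rho$ be the disc of radius $\rho$, and put $\mathbb D=\mathbb D_1$. For a univalent map $f:\mathbb D\to\Sigma$, we denote by $v[f]$ the insertion of a state $v$ in the coordinate $f$. We write $\Delta(v)=h+\bar h$ for its dimension.

**Lemma 1.1.** *There is $R>1$ such that, for every closed $\Sigma$, any number of maps $f_i$ with disjoint images, and homogeneous states $v_i$,*
$$\Big|\Big\langle\prod_i v_i[f_i]\Big\rangle_\Sigma\Big|\le C_\Sigma\prod_iR^{\Delta(v_i)}\|v_i\| .$$
*The same holds on the sphere for an odd integral lattice.*

*Proof.* Insert coherent states $\exp(\sum_m t_{i,m}a_{-m}/\sqrt m+\sum_m t'_{i,m}\bar a_{-m}/\sqrt m)\,e^{\gamma_i}$ with $\sum\gamma_i=0$. Let $\rho_i$ be the real density $\gamma_i^{\rm left}+2\operatorname{Re}\sum_m\sqrt m\,t_{i,m}\zeta^{-m}$ on a circle $|\zeta|=r<1$ of the $i$-th disc, and put $\rho=\sum\rho_i$. The correlation function is a constant times a sum over $p\in\Gamma^{\rm genus}$. Each term is the product of a sign, the factor
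$$\exp\Big(\tfrac12\iint\rho\rho\log E-\tfrac12\sum_i\iint\rho_i\rho_i\log(\zeta-\zeta')+\pi i\,p\mathsf Bp+2\pi i\,p\!\int\!\rho\,\mathfrak a\Big)\tag{1.1}$$
with the left component of $p$, and the analogous anti-holomorphic factor. Here $E$ is the prime form, $\mathsf B$ the period matrix and $\mathfrak a$ the Abel map.

Complete the square in $p$. The modulus of (1.1) becomes a shifted Gaussian in $p$ times
$$\exp\Big(-\tfrac12\mathcal E(\rho)+\tfrac12\sum_i\mathcal E_0(\rho_i)\Big).$$
Here $\mathcal E(\rho)\ge0$ is the Coulomb energy of the neutral density $\rho$ on $\Sigma$. The self-energy $\mathcal E_0(\rho_i)=-\iint\rho_i\rho_i\log|\zeta-\zeta'|$ tends to $\|t_i\|^2$ as $r\to1$. The Gaussian sum is largest without a shift.

Hence the correlation function is at most $C_\Sigma\exp\frac12\sum_i(\|t_i\|^2+\|t_i'\|^2)$. By Cauchy's estimate, each normalized oscillator monomial costs at most $e^{\Delta/2}$. The number of monomials of dimension $\Delta$ is at most $C^\Delta$. ∎

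Let $\mathcal B$ be a unitary subalgebra of a lattice theory, and let $U$ be open in a Riemann surface. Consider the products $\prod v_i[f_i]$, with $v_i\in\mathcal B$ and disjoint images in $U$, and give them the weights $\prod R^{\Delta(v_i)}\|v_i\|$. Let $\mathcal A(U)$ be the weighted $\ell^1$-space which they span, modulo the closed span of the following relations:

- multilinearity, and $\mathbf 1[f]=1$;
- the operator product expansion, which replaces the factors inside $f(\mathbb D_{1/2R})$ by their state $\sum_\Delta v_\Delta[f]$, whenever the other factors avoid $f(\mathbb D)$.

If the factors lie in $f(\mathbb D_\rho)$, reflection in the circle $|\zeta|=\rho$ and Lemma 1.1 bound $\|v_\Delta\|$ by $C\rho^\Delta$ times their weight. Thus the expansion converges, and we have:

- **A1)** Biholomorphisms act isometrically. For disjoint $U_1,\dots,U_k\subset U$, the product $\prod\mathcal A(U_i)\to\mathcal A(U)$ has norm at most one.
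- **A2)** For closed $\Sigma$, the functional $\langle\cdot\rangle_\Sigma$ is bounded on $\mathcal A(\Sigma)$.
- **A3)** For $\rho\le1/2R$, every $X\in\mathcal A(\mathbb D_\rho)$ is a sum of local fields $\sum_\Delta X_\Delta(0)$ in $\mathcal A(\mathbb D)$. The terms with $\Delta\ge d$ have total norm at most $C_d\,\rho^d\|X\|$.

For superalgebras we only use $U\subset\mathbb C$.

## 2. A code conformal field theory

### 2.1. The model

Let $V$ be the $A_1$ lattice vertex algebra, and let $V'$ be its module with lowest weight space $\mathbb C^2$ of weight $\frac14$. Take ten holomorphic copies of $V$, indexed by $*$ and by $(a,k)$ with $a,k\in\{1,2,3\}$. Take six anti-holomorphic copies, indexed by $0,\dots,5$. A codeword $(I;I')$, that is, a pair of sets of indices, defines the module with $V'$ at these positions and $V$ elsewhere.

Set $T_a=\{*,(a,1),(a,2),(a,3)\}$. The codewords
$$(T_a;\{0,a\})\quad(a=1,2,3),\qquad(\emptyset;\{0,\dots,5\})$$
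generate a code whose lattice is odd and integral. Let $\tilde F$ be its full vertex superalgebra. The commutant $F'$ of the anti-holomorphic factor $0$ corresponds to the code generated by the words $(T_a;\{1,\dots,5\}\setminus\{a\})$. This code is isotropic for the form $(|I|-|I'|)/4$ modulo $\mathbb Z$.

Add four more anti-holomorphic copies of $V$, and extend the code of $F'$ to a maximal isotropic code. The form is now Witt trivial, so we obtain an even unimodular lattice $\Gamma\subset\mathbb R^{10,10}$. Let $F\supset F'$ be its theory. Since $V^{\otimes2}$ contains $L(\frac12,0)^{\otimes4}$ conformally, $F$ is a $(20,20)$-code conformal field theory in the sense of [M1]. Its holomorphic states form a lattice vertex algebra $V_\Lambda$.

Let $Q_8\subset\mathrm{SU}(2)$ be the quaternion group, and identify $Q_8/\{\pm1\}$ with $\mathbb F_4$. The preimage of the hexacode in $Q_8^6$ acts on $(\mathbb C^2)^{\otimes6}$ by commuting involutions. Let $G$ be a joint eigenvector and $H$ its stabilizer. Then $H$ contains the even sign changes and maps onto the hexacode.

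After normalization, $G\in\tilde F_{0,3/2}$ is an $N=1$ supercurrent for the anti-holomorphic Virasoro algebra of $\tilde F$ [GTVW, HM]:
$$G_{-1/2}^2=\bar L_{-1},\qquad\{G_{1/2},G_{-1/2}\}=2\bar L_0 .$$
Let $j$ be the Cartan current of the factor $0$, with charges $\pm1$ on $\mathbb C^2$. Then $G$ is a sum of $j$-primary fields of charges $\pm1$. Hence
$$G_{1/2}=[j_1,[j_0,G_{-1/2}]].\tag{2.1}$$

### 2.2. Invariant fields

Let $\sigma$ be the automorphism of $Q_8$ which permutes the three imaginary units cyclically. Let $\Theta$ be the group generated by:

- the diagonal $Q_8$ acting on the ten holomorphic factors;
- for each $p\in H$ with $p_0=1$, the element acting by $p$ on the anti-holomorphic factors and by $\sigma^k(p_a)$ on the factor $(a,k)$.

Set $\mathcal B=\tilde F^\Theta$ and $\mathcal B'=\mathcal B\cap F'$. Note that $G,j\in\mathcal B$.

Let $E_a\subset(\mathbb C^2)^{\otimes T_a}$ be the space fixed by the diagonal $Q_8$. It has a basis of four vectors $C_\alpha=e^\alpha\pm e^{-\alpha}$. Here $\pm\alpha$ runs over the vectors $(\pm1,\pm1,\pm1,\pm1)/\sqrt2$ on $T_a$ with an even number of minus signs.

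**Lemma 2.1.**

1. *The holomorphic weights of $\mathcal B$ are $0$, $1$, or at least $\frac32$. Moreover $\mathcal B_{1,0}=\mathcal B_{0,1/2}=0$.*
2. *We have $j_0^2=1$ on $\mathcal B_{1,1/2}$. The operator $G_{-1/2}$ maps this space isomorphically onto $\mathfrak M=\mathcal B_{1,1}$. The space $\mathfrak M$ lies in $\mathcal B'$ and has dimension $12$.*
3. *Apart from the vacuum, all dimensions in $\mathcal B'$ are integers $\ge2$.*
4. *Write $\varphi\in\mathfrak M$ as $\sum_\mu C_\mu\otimes\bar\varphi_\mu$, with orthonormal anti-holomorphic parts $\bar\varphi_\mu$. For $\varphi$ outside a proper algebraic subset, the $C_\mu$ span $E_1\oplus E_2\oplus E_3$.*

*Proof.* The nonzero sums of the $T_a$ have sizes $4$, $6$ and $10$. The diagonal $Q_8$ fixes no current. So the invariant fields of holomorphic weight one have their holomorphic parts in the spaces $E_a$. Their anti-holomorphic parts lie in the module $\{0,a\}$, of lowest weight $\frac12$, or in the module $\{1,\dots,5\}\setminus\{a\}$, of lowest weight $1$. This gives (1).

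The hexacode is a $[6,3,4]$ code over $\mathbb F_4$. Hence the elements $p\in H$ with $p_0=1$ take all values $p_a\in Q_8$, for each $a=1,\dots,5$. In particular, $\Theta$ fixes no current of these five factors. The other nonzero codewords of $F'$ have lowest weights $(1,1)$, $(\frac32,\frac12)$ and $(\frac52,\frac12)$. This gives (3).

The element $(1,\sigma q,\sigma^2q,q)$ commutes with the diagonal $Q_8$ on $(\mathbb C^2)^{\otimes T_a}$, and $q=-1$ acts by $-1$. Thus $E_a$ is the sum of two copies of $\mathbb C^2$. So is $\mathbb C^2_0\otimes\mathbb C^2_a$, where $Q_8$ acts on the second factor. Therefore
$$\mathcal B_{1,1/2}=\bigoplus_a\big(E_a\otimes\mathbb C^2_0\otimes\mathbb C^2_a\big)^{Q_8}\cong\bigoplus_aM_2(\mathbb C).$$

The elements with $p_0=p_a=1$ act trivially on $E_a$. They lie over four codewords. Those over nonzero codewords are traceless on the space $(\mathbb C^2)^{\otimes4}$ of weight one. So their fixed space there has dimension four. It contains $G_{-1/2}(\mathbb C^2_0\otimes\mathbb C^2_a)$, which also has dimension four, because $G_{1/2}G_{-1/2}=1$ on $\mathbb C^2_0\otimes\mathbb C^2_a$. This proves (2). Statement (4) holds when the three matrices are invertible. ∎

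Let $\mathfrak M_{\mathbb R}$ be the real form of $\mathfrak M$ consisting of hermitian fields.

## 3. The formal deformation

### 3.1. Renormalized products

Fix $O\in\mathcal B_{1,1/2}$ and put $\varphi=G_{-1/2}O$. For $U\subset\mathbb C$, set $\mathcal T(U)=C_c^\infty(U)\varphi\oplus C_c^\infty(U)O$, where the second summand is odd. A *system of products* is a sequence of continuous, even, graded symmetric maps $T_n:\mathcal T(U)^{\otimes n}\to\mathcal A(U)$, compatible with enlarging $U$, such that:

- **P1)** $T_1(\psi A)=\int\psi(x)A(x)\,d^2x$, and $T_n$ is covariant under translations and rotations.
- **P2)** $T_n=T_kT_{n-k}$ if the first $k$ arguments and the remaining ones are supported in disjoint open sets.
- **P3)** Shrink $U$ and the test functions by a factor $\rho\le1$. Then $T_n=O(\rho^{k/2-\epsilon})$ in $\mathcal A(\rho U)$ for every $\epsilon>0$, uniformly on bounded sets of test functions. Here $k$ is the number of arguments $O$.

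A *local term* is an integral $\int\mathcal P\,B$, where $B\in\mathcal B$ and $\mathcal P$ is a product of derivatives of the test functions. Its *weight* is the weight of $B$, plus $(1,0)$ for each $\partial$, plus $(0,1)$ for each $\bar\partial$, plus $(0,\frac12)$ for each argument $O$.

**Lemma 3.1.**

1. *Any $T_1,\dots,T_{n-1}$ satisfying (P1)–(P3) can be extended by some $T_n$.*
2. *Let $X$ be a translation covariant $n$-linear map supported on the total diagonal. Suppose that $X$ has the same rotation behavior and scaling bound as $T_n$ followed by an operator which raises weights by $(d,\bar d)$. Then $X$ is a finite sum of local terms of weights $(1+d-\kappa,1+\bar d-\kappa)$ with $\kappa\ge0$.*

*Proof.* Away from the total diagonal, $T_n$ is determined by (P2), and it satisfies (P3) there. Decompose a test function dyadically according to the diameter $\rho$ of the configuration. Decompose each part further into $O(\rho^{-2})$ pieces supported in discs of radius $O(\rho)$.

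Expand each piece in local fields at the first point. By (A3), the terms of dimension $>2$, hence $\ge\frac52$, have an absolutely convergent sum. The finitely many other terms have scalar distributions as coefficients. These extend to the diagonal with the same scaling degree [BF, Theorems 5.2 and 5.3]. Symmetrizing and averaging over rotations proves (1).

In (2), each coefficient is a distribution supported at the origin of the relative coordinates. It is therefore a combination of derivatives of the delta function. The scaling bound limits the dimension, and rotation covariance fixes the spin. ∎

We use the generating series
$$S(J)=\sum_n\frac{T_n\big((J\varphi)^{\otimes n}\big)}{n!},\qquad W(\psi)=\sum_n\frac{T_{n+1}\big(\psi O\otimes(J\varphi)^{\otimes n}\big)}{n!}.$$

### 3.2. Conformal invariance

**Proposition 3.2.** *For each $\varphi\in\mathfrak M$ and each Riemann surface with a conformal metric $\gamma$, there is a formal series $S_\gamma(J)=1+\int J\varphi+\cdots$ with values in the observables of $\mathcal B'$ such that:*

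1. *it is natural under isometric embeddings, and multiplicative for disjoint supports;*
2. *a change of $\gamma$ multiplies it by a scalar series, which equals $1$ if the two metrics agree on the support of $dJ$.*

*Proof.* Each identity below is proved by induction on $n$. Modes of chiral fields act by contour integrals, so they are derivations on products with disjoint supports. By (P2) and the induction hypothesis, the *defect* of the identity at order $n$ is supported on the diagonal. Lemmas 3.1 and 2.1 then list the possible defects.

*Step 1: supersymmetry.* Define odd operators on $\mathcal T$ by
$$\begin{aligned}
q(\psi O)&=\psi\varphi,& q(\psi\varphi)&=-(\bar\partial\psi)O,\\
s(\psi O)&=\bar x\psi\varphi,& s(\psi\varphi)&=-\bar x(\bar\partial\psi)O,\\
h(\psi O)&=0,& h(\psi\varphi)&=\psi O,
\end{aligned}$$
and extend them to tensors as derivations. We have $G_{-1/2}T_1=T_1q$ and $G_{1/2}T_1=T_1s$.

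We claim that $T_n$ can be chosen with $G_{-1/2}T_n=T_nq$. Let $X=G_{-1/2}T_n-T_nq$ be the defect. Translation covariance and $q^2=-\bar\partial$ give $G_{-1/2}X+Xq=0$. On $n$ arguments we have $qh+hq=n$. Hence $T_n+Xh/n$ has no defect, and it still satisfies (P1)–(P3). We fix this choice.

*Step 2: $S(J)$ takes values in $\mathcal B'$.* By induction, $T_n((J\varphi)^{\otimes n})$ differs from a $\mathcal B'$-valued extension by local terms of weight $(1,1)$ or $(0,0)$. Besides scalars, these are $\int J^nB$ with $B\in\mathfrak M\subset\mathcal B'$, and $\int J^{n-1}\partial J\,B$ with $B\in\mathcal B_{0,1}$. The latter vanish because $\partial B=0$. In particular $j_0S=j_1S=0$.

*Step 3: the current $j$.* We claim that
$$j_0^2W(\psi)=W(\psi),\qquad j_1W(\psi)=j_0W(\bar x\psi).$$
The first defect has the form $\int\psi J^{n-1}B$ with $B\in\mathcal B_{1,1/2}$. It lies in both the image and the kernel of the semisimple operator $j_0^2-1$, so it vanishes. The second defect is translation covariant and has anti-holomorphic weight at most $0$. The argument $O$ alone contributes $\frac12$, so this defect also vanishes.

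By Step 1, $G_{-1/2}S=W(-\bar\partial J)$. Now (2.1) gives
$$G_{1/2}S=j_1j_0W(-\bar\partial J)=W(-\bar x\bar\partial J).$$
Thus $G_{1/2}T_n=T_ns$ when no argument is $O$.

*Step 4: dilations.* Consider the same identity with one argument $O$. Its defect is translation covariant by Step 1, and has weight $(1,\frac12)$. Since $\mathcal B_{1,0}=0$, it is a multiple of the scalar $\int\psi J^{n-2}\partial J$. By induction, the identity therefore holds for $W(\psi)$ up to a term $\big(\int\psi\,\zeta_1(J)\partial J\big)S$, where $\zeta_1$ is a formal series.

We have $(sq+qs)(J\varphi)=-2\bar x(\bar\partial J)\varphi$. Applying $\{G_{1/2},G_{-1/2}\}$ to $S$, we obtain
$$\bar L_0S(J)=-S'(J)(\bar x\bar\partial J)+\Big(\int\zeta(J)\,\partial J\,\bar\partial J\Big)S(J)$$
with $\zeta=-\zeta_1/2$. Rotation covariance gives the corresponding identity for $L_0$.

*Step 5: conformal maps.* For $\xi=x^{m+1}$ with $m\ge1$, we claim that
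$$L_mS(J)=-S'(J)(\xi\,\partial J)+\Big(\int\xi'\,\zeta(J)\,\partial J\,\bar\partial J\Big)S(J).$$
By induction on $m$, the defect is translation covariant. Its holomorphic weight is at most $1-m$. The only possibilities occur for $m=1$. They are $\int J^nB$ with $B\in\mathcal B'_{0,1}=0$, and $\int J^{n-1}\bar\partial J=0$. The same argument applies to $\bar L_m$.

A univalent map of a disc is joined to the identity through univalent maps. Integrating along such a path gives
$$f_*S(J)=\exp\Big(\int2\log|f'|\,\zeta(J)\,\partial J\,\bar\partial J\Big)S(J\circ f^{-1}).$$
In a chart with $\gamma=e^{2\omega}|dz|^2$, set $S_\gamma(J)=\exp\big(-2\int\omega\,\zeta(J)\,\partial J\,\bar\partial J\big)S(J)$. This is independent of the chart. By (P2), these local definitions glue on any surface. ∎

## 4. The renormalization group

From now on, $\mathcal A$ denotes the observables of $\mathcal B'$.

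### 4.1. Tilings and polymers

Fix a large integer $L$. A *tiling* $\mathsf P$ of a surface with a conformal metric consists of:

- a compact set, called the *support*;
- a closed subset containing the boundary of the support, called the *seam*;
- on the rest of the support, a local holomorphic coordinate $z$, defined up to adding elements of $L^{-j_0}\mathbb Z[i]$.

Put $r=L^{-j_0}$. We call $\mathsf P$ *admissible* with constant $N$ if the following hold.

- **T1)** The coordinate at any point extends univalently to the ball of radius $Dr$ around it, with $\frac12\le|dz|\le2$. Here $D$ is a large constant depending only on $N$. At most $N$ coordinates occur in a ball of radius $r$.
- **T2)** For $s'\le s\le r$, the part of the seam in a ball of radius $s$ is covered by $Ns/s'$ balls of radius $s'$.

A tiling is *standard* if its seam is piecewise smooth with at most three arcs at each point, and its coordinates extend across the seam with $\frac12\le|dz|\le2$. Duals of fine triangulations give standard tilings with $|dz|$ as close to $1$ as we like. A standard tiling is admissible, with an absolute constant, for all large $j_0$.

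We fix $N$ large enough to allow the superposition of two standard tilings, a union of grid squares of side $r$, and a circle. Constants $C$ depend only on $N$. Constants $C'$ may also depend on $L$ and on the number $A$ below.

A *cell* of level $j\ge j_0$ is a square of the grid $L^{-j}\mathbb Z[i]$ which meets the region where its coordinate is used. For a cell $B$, let $B^+$ be the concentric open square of twice the side. Two cells *touch* if these neighborhoods meet. A *polymer* is a set $X$ of cells which is connected for this relation. Put $X^+=\bigcup_{B\in X}B^+$. Two polymers are *compatible* if these sets are disjoint.

An *activity* $K$ assigns an element $K(X)\in\mathcal A(X^+)$ to each polymer. For a large number $A$, set
$$\|K\|=\sup_B\sum_{X\ni B}A^{|X|}\|K(X)\|,\qquad\Xi(K)=\sum_{\{X_i\}\text{ compatible}}\ \prod_iK(X_i).$$

Let $\bar X$ be the polymer of level $j-1$ formed by the parents of the cells of $X$. Cut a walk around a spanning tree of $X$ into segments of length $L$. This shows that $|\bar X|\le C(1+|X|/L)$. Hence there is $m_0$, independent of large $L$, such that
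$$|\bar X|\le|X|/2\quad\text{if }|X|>m_0.\tag{4.1}$$
Polymers with at most $m_0$ cells are called *small*.

A polymer is *regular* if $X^+$ has distance more than $100L^{-j}$ from the seam and the coordinate has a univalent branch on $X^+$. If $\bar X$ is contained in a regular polymer, then $X$ is regular.

### 4.2. One step

Let $K$ be an activity of level $j$. For a small polymer $Y$ of level $j-1$, set
$$\nu(Y)=-\sum_{\bar X=Y}\langle K(X)\rangle_Y .$$
Here $\langle\cdot\rangle_Y$ is the vacuum component, averaged over the coordinates of the cells of $Y$. Expand the product $\prod_Y(1+\nu(Y))\,\Xi(K)$.

Each term is a product of *objects*. An object is either a factor $K(X)$, with support $\bar X$, or a factor $\nu(Y)$, with support $Y$. For a polymer $Y'$, let $K'(Y')$ be the sum of the terms whose supports have union $Y'$. Grouping each term into connected components gives
$$\Xi(K')=\prod_Y(1+\nu(Y))\ \Xi(K).\tag{4.2}$$

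**Lemma 4.1.** *The map $K\mapsto K'$ is holomorphic and bounded on a ball, uniformly in the tiling and the level. Its linear part is $\sum_{\bar X=Y}K(X)$, with the vacuum component removed when $Y$ is small.*

*Proof.* Fix a constant $c$, and take $A\ge e^c$. By (4.1), the objects whose support contains a given cell satisfy
$$\sum(e^cA)^{|\mathrm{support}|}\,\|\mathrm{object}\|\le C'\|K\|.$$
Each cell touches at most $C$ others. For $c$ large, the factor $e^{c|\mathrm{support}|}$ pays for attaching further objects along a spanning tree. This is the usual tree estimate [Br]. By (A1), the terms with $k$ objects therefore contribute at most $(C'\|K\|)^k$. ∎

Let $\mathfrak K$ be the Banach space of activities on the unit grid of $\mathbb C$ which are covariant under lattice translations and under rotation by $i$. The step above, followed by rescaling, defines a map $\mathcal R$ near $0\in\mathfrak K$.

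We say that an activity on a tiling has *bulk* $K\in\mathfrak K$ if it equals the rescaled $K$ on all regular polymers. Its image under one step then has bulk $\mathcal RK$.

For $K\in\mathfrak K$ and a cell $B$, set
$$m(K)=\sum_{X\ni B\text{ small}}|X|^{-1}K(X)_2 .$$
By Lemma 2.1 (3), the component $K(X)_2$ of dimension two does not depend on the center of expansion. Its spins are at most $2$ in absolute value. Rotation covariance therefore gives $m(K)\in\mathfrak M$.

For $g\in\mathfrak M$, let $\iota(g)$ be the activity equal to $\int_Bg$ on single cells and $0$ otherwise. Then $m\iota=\mathrm{id}$, $\mathcal R'(0)\iota=\iota$ and $\|\iota m\|\le C$.

**Lemma 4.2.** *Put $\epsilon=C(L^{-1}+L^2A^{-m_0/2})$.*

1. *On $\mathfrak K$, we have $\|\mathcal R'(0)-\iota m\|\le\epsilon$.*
2. *On activities supported on irregular polymers, the linear part of the step has norm at most $\epsilon$.*

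*Proof.* A cell has at most $L^2$ children. By (4.1), the polymers which are not small contribute at most $CL^2A^{-m_0/2}$.

Let $X$ be small. By (A3) and Lemma 2.1 (3), in $\mathcal A(\bar X^+)$ the element $K(X)$ is the sum of a scalar, a field of dimension two with norm $O(L^{-2})\|K(X)\|$, and a remainder $O(L^{-3})\|K(X)\|$. The scalar is removed.

In (2), condition (T2) shows that only $O(L)$ children of a cell belong to small irregular polymers. They contribute $O(L^{-1})$.

In (1), the remainders contribute $O(L^{-1})$, and so do the polymers with $|\bar X|>1$. The other terms form a Riemann sum for $\iota m(K)$, with error $O(L^{-1})$. ∎

We choose $L$, and then $A$, so that $\epsilon$ is small. By the implicit function theorem, there is a holomorphic map $K^*(g)=\iota(g)+O(|g|^2)$ such that
$$m(K^*(g))=g,\qquad\mathcal RK^*(g)=K^*(g)+\iota(\beta(g)),\qquad\beta(g)=O(|g|^2).$$
Write $K=K^*(g)+\kappa$ with $m(\kappa)=0$. Then $\mathcal R$ takes the form
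$$g'=g+\beta(g)+O(\|\kappa\|),\qquad\kappa'=\mathsf T\kappa+O\big((|g|+\|\kappa\|)\|\kappa\|+|g||\beta(g)|\big),\tag{4.3}$$
where $\mathsf T$ is linear and $\|\mathsf T\|\le\frac14$. On a tiling, the irregular part of a small activity evolves by a contraction with constant $\frac12$, which depends on the bulk in a Lipschitz way.

### 4.3. Fixed points

We first represent the formal deformation by activities. Fix $\varphi$, a tiling and a level $j$. We make the following choices, by a local rule and with uniformly bounded derivatives at the scale $L^{-j}$.

- A cutoff $\chi_j$, supported in the support of the tiling, and equal to $1$ except within $50L^{-j}$ of its boundary.
- Functions $p_B\in C_c^\infty(B^+)$ with sum $\chi_j$. Away from the seam they are the rescaled translates of one symmetric bump function.
- A conformal metric $\gamma_j$, equal to $L^{2j}|dz|^2$ away from the seam.

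With $p_Y=\sum_{B\in Y}p_B$, set
$$K^S_j(X)=\sum_{Y\subset X}(-1)^{|X\setminus Y|}S_{\gamma_j}(\lambda p_Y).$$
The right-hand side is multiplicative over connected components. Möbius inversion therefore gives $\Xi(K_j^S)=S_{\gamma_j}(\lambda\chi_j)$.

We have $K_j^S(X)=O(\lambda^{|X|})$, so each coefficient in $\lambda$ involves polymers of bounded size. By Proposition 3.2 and rescaling, each coefficient is bounded uniformly in $j$. The bulk $K^S\in\mathfrak K[[\lambda]]$ does not depend on $j$ or on the tiling.

**Proposition 4.3.** *The function $\beta$ vanishes identically.*

*Proof.* Suppose not. Let $b$ be the lowest homogeneous part of $\beta$, of degree $n\ge2$. Choose $\varphi$ with $b(\varphi)\ne0$, and work modulo $\lambda^{n+1}$.

Put $K_i=\mathcal R^iK^S$, and apply (4.3) coefficient by coefficient. The component $\kappa_i$ tends to $0$ exponentially. The coefficients of $g_i$ of order less than $n$ converge. The coefficient of $\lambda$ in $g_i$ equals $\varphi$, since $m$ is conserved by the linear step on activities supported on single cells. Hence
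$$K_{i+1}-K_i\longrightarrow\lambda^n\iota(b(\varphi)).$$

Take as tiling a single square $Q\subset\mathbb C$. Up to scalar factors, $S(\lambda\chi_j)$ has two representations at level $j$. The first is $K_j^S$, with bulk $K_0$. For the second, partition the same function $\chi_j$ at level $j+1$ and apply one step. This representation has bulk $K_1$.

Run both down to level $j_0$, and let $j\to\infty$. By the contraction on irregular polymers, their difference tends to $0$ in orders less than $n$. In order $n$, the difference satisfies the linearized recursion with an error tending to $0$. The activity $B\mapsto\int_{B\cap Q}b(\varphi)$ solves this recursion and has the required bulk. By the contraction again, it is the limit of the difference.

Thus two observables which are proportional to each other have a difference tending to $\lambda^n\int_Qb(\varphi)$. Their vacuum components show that the factor of proportionality tends to $1$. Hence $\int_Qb(\varphi)=0$, a contradiction. ∎

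So $K^*(g)$ is a fixed point. For a tiling $\mathsf P$, let $\Xi_j(g)=\Xi(K)$, where $K$ is the activity of level $j$ equal to $K^*(g)$ on regular polymers and to $0$ on the others. Let $N_j(g)$ be the product of all the factors $1+\nu(Y)$ which occur in the steps from level $j$ to level $j_0$. Define $N_j^S$ in the same way from $K_j^S$.

**Theorem 4.4.** *There is $g_0>0$, independent of the admissible tiling, with the following properties.*

1. *For $|g|<g_0$, the observables $N_j\Xi_j$ converge to $\Xi_{\mathsf P}(g)=\Xi(K)$. Here $K$ is an activity of level $j_0$, holomorphic in $g$, with $\|K\|\le C'|g|$. The convergence of the activities is uniform in $g$ and $\mathsf P$.*
2. *For each $\varphi\in\mathfrak M$, there is a formal arc $g_\varphi(\lambda)=\lambda\varphi+O(\lambda^2)$, independent of $\mathsf P$, such that*
$$N_j^S\,S_{\gamma_j}(\lambda\chi_j)\longrightarrow\Xi_{\mathsf P}(g_\varphi(\lambda))$$
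*coefficient by coefficient.*

*Proof.* Statement (1) follows from (4.2) and the contraction on irregular polymers. By (4.3) with $\beta=0$, the orbit of any small $K\in\mathfrak K$ converges exponentially to a fixed point $K^*(g)$, with $g$ holomorphic in $K$. Hence initial data with bulk $K$ and arbitrary small irregular parts have the limit $\Xi_{\mathsf P}(g)$. Apply this to the polynomial truncations of $K_j^S$, for small complex $\lambda$. This proves (2). ∎

We will use three further facts.

- A factor $1+\nu(Y)$ of level $i$ depends only on the tiling within distance $CL^{-i}$ of $Y$.
- Changing $j_0$ multiplies $\Xi_{\mathsf P}$ by a nowhere vanishing holomorphic function.
- A holomorphic function of $g$ which vanishes along every arc $g_\varphi$ is zero, because its lowest homogeneous part vanishes at every $\varphi$.

## 5. The deformed conformal field theory

### 5.1. Change of tiling

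**Proposition 5.1.** *After decreasing $g_0$ once, the following holds. Let $\mathsf P$ and $\mathsf P'$ be standard tilings with the same support, which agree near its boundary. Then $\Xi_{\mathsf P}=c(g)\,\Xi_{\mathsf P'}$, where $c$ is holomorphic and nowhere zero on $|g|<g_0$. For large $j_0$, the function $c$ depends only on a neighborhood of the set where the tilings differ.*

*Proof.* Suppose first that two admissible tilings differ only in a ball of radius $Cr$, far from the boundary of the support. Make the auxiliary choices of Section 4.3 equal away from this ball. By Proposition 3.2 (2), the series $S_{\gamma_j}(\lambda\chi_j)$ is the same for both tilings. The ratio of the two products $N_j^S$ depends only on a larger ball of radius $Cr$. By Theorem 4.4 (2), the two observables are proportional along each arc, with a factor depending only on this larger ball.

Truncate both tilings to a still larger ball of radius $Cr$. The factor does not change. The truncated tilings have boundedly many cells of level $j_0$. So the vacuum components of their observables are $1+O(C'|g|)$. Let $c(g)$ be the ratio of these components. It is holomorphic and nowhere zero for a uniform $g_0$. The identity holds with this $c$ along every arc, and hence identically.

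In general, pass from $\mathsf P'$ to $\mathsf P$ one cell of level $j_0$ at a time. At each stage, use $\mathsf P$ on the cells already treated and $\mathsf P'$ elsewhere, inserting a new seam only where the two differ. All these tilings are admissible. If the tilings belong to different metrics, join the metrics in finitely many small steps, and use standard tilings with $|dz|$ close to $1$. ∎

### 5.2. Amplitudes

Let $\Sigma$ be a bordered surface, and choose a standard tiling with support $\Sigma$. Near each boundary circle, we require that the coordinate $z$ extend the parametrization and that the metric be $|dz|^2$.

Under sewing, the common circle becomes part of the seam. No regular polymer comes near it, so $\Xi_j$ is exactly multiplicative. By locality, sewing multiplies $N_j$ by a factor $b_j(g)$ which does not depend on the surfaces. We have $b_j(0)=1$, and $b_j$ has no zeros. Let $n$ be the number of boundary circles, and set
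$$\mathcal U_j(\Sigma)=b_j^{\,n/2}\,N_j\cdot\big(\text{amplitude of }F\text{ on }\Sigma\text{ with the insertion }\Xi_j\big).$$

These operators act on the Hilbert space $\mathcal H_0$ of $F$, and they satisfy sewing exactly for tiled surfaces. For real $g$, the fixed point $K^*(g)$ is invariant under the antilinear reflection, by uniqueness. Hence $b_j>0$, and mirror images give adjoints.

If tiled pieces are sewn to a closed surface $X$, their contraction converges to $\mathcal Z(X)=\langle\Xi_{\mathsf P}\rangle_X$. In particular, the Hilbert–Schmidt norm of $\mathcal U_j(\Sigma)$ converges, as one sees from the double of $\Sigma$.

**Proposition 5.2.** *For real $g$ with $|g|<g_0$, the operators $\mathcal U_j$ have a limit which satisfies (S1)–(S3).*

*Proof.* Let $\mathcal U_j$ and $\mathcal U_j'$ come from two tilings of $\Sigma$. Pair both with the mirror images of both. Proposition 5.1 then gives
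$$\|\mathcal U_j-c\,\mathcal U_j'\|_{\rm HS}\to0\quad\text{for some }c\ne0.\tag{5.1}$$

Take an ultrapower of $\mathcal H_0$ along a free ultrafilter in $j$. Give $C_{it}$ a mirror symmetric tiling. The operators $a_j(t)=\mathcal U_j(C_{it})$ are then self-adjoint, with bounded Hilbert–Schmidt norm. They are approximated in operator norm by their spectral truncations of rank $k$, with error $O(k^{-1/2})$ uniformly in $j$. So they induce compact operators on the ultrapower.

By (5.1), these operators form a semigroup up to nonzero scalars. Hence their ranges have the same closure, which we call $\mathcal H$.

Split off a thin cylinder at each boundary circle of $\Sigma$. Then $\mathcal U_j(\Sigma)$ is a bounded sequence of Hilbert–Schmidt tensors, with $a_j(t)$ applied to every leg. The uniform finite rank approximation shows that it defines a Hilbert–Schmidt operator $\mathcal U(\Sigma)$ between tensor powers of $\mathcal H$. It also shows that inner products and contractions pass to the limit. By (5.1), $\mathcal U(\Sigma)$ is independent of the tiling up to a nonzero scalar. This proves (S1) and (S2).

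For (S3), let $\Sigma_u$ be a family, with coordinates depending continuously on $u$. At $u=0$, put the grids and the interior seams in general position. For each fixed $j$, the cells and their incidences are then constant near $u=0$. The pairings $\langle\mathcal U_j(\Sigma_u),\mathcal U_j(\Sigma_{u'})\rangle$ are continuous there, by Lemma 1.1 and dominated convergence. They converge uniformly as $j\to\infty$, by Theorem 4.4 (1). Hence $\mathcal U(\Sigma_u)$ is continuous at $u=0$. ∎

### 5.3. Modular invariance and the vacuum

**Lemma 5.3.** *Let $(X_k)$ and $(X'_k)$ be two families of closed surfaces sewn from the same collection of tiled pieces. Suppose that $\prod_k\langle S(\lambda)\rangle_{X_k}=\kappa\prod_k\langle S(\lambda)\rangle_{X_k'}$ for every $\varphi$, with a constant $\kappa$. Then $\prod_k\mathcal Z(X_k)=\kappa\prod_k\mathcal Z(X'_k)$.*

*Proof.* By locality, the factors $N_j^S$ have the same product on both sides. Theorem 4.4 (2) gives the identity along every arc. ∎

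Here $S(\lambda)$ has constant coupling, so it does not depend on the metric.

**Theorem 5.4.** *For small $g\in\mathfrak M_{\mathbb R}$, the limit is a compact unitary conformal field theory $F_g$ of central charge $(10,10)$. Its partition function is real analytic in $g$. As a space graded by $(\Delta,P)$, its subspace $\mathcal H^{\rm vac}$ is the completion of $L(10,0)\otimes\overline{L(10,0)}$.*

*Proof.* Decrease $g_0$ so that $\mathcal Z\ne0$ for one tiled sphere and all complex $|g|<g_0$. By Proposition 5.1, this then holds for every tiled sphere.

The amplitude $\Omega$ of the unit disc is therefore nonzero, and it is an eigenvector of every cylinder with nonzero eigenvalue. Normalize the amplitude $a(\tau)$ of $C_\tau$ by $a(\tau)\Omega=\Omega$. These operators form a continuous semigroup of injective compact operators with $a(\tau)^*=a(-\bar\tau)$. Hence $a(\tau)=e^{-2\pi t\Delta+2\pi i\theta P}$.

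Let $\mathbb T_\tau$ be the torus obtained from $C_\tau$. Let $\mathbb S_\tau$ be the sphere obtained by capping $C_\tau$ with two discs, and $\mathbb S_0$ the sphere made of the two discs. Then
$$Z(\tau)=e^{2\pi t\cdot10/12}\ \frac{\mathcal Z(\mathbb T_\tau)\,\mathcal Z(\mathbb S_0)}{\mathcal Z(\mathbb S_\tau)},$$
which is holomorphic in $g$.

By Proposition 3.2, the series $\langle S(\lambda)\rangle_{\mathbb T_\tau}$ is modular invariant. On a sphere, $\langle S(\lambda)\rangle$ is the undeformed amplitude times a series which does not depend on the metric. In particular,
$$\langle S(\lambda)\rangle_{\mathbb S_\tau}=e^{2\pi t\cdot10/12}\langle S(\lambda)\rangle_{\mathbb S_0}.$$
For modular equivalent $\tau$ and $\tau'$, apply Lemma 5.3 to $(\mathbb T_\tau,\mathbb S_{\tau'})$ and $(\mathbb T_{\tau'},\mathbb S_\tau)$. This gives (S5).

The traces of the powers of $a(i)$ are continuous in $g$, so its eigenvalues are continuous. At $g=0$, the eigenvalue $1$ is simple and is the largest one. The same is therefore true for small $g$, which gives (S4).

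Finally, normalize the amplitude of each parametrized disc to have inner product $1$ with the unit vector $\Omega$. By Lemma 5.3, the inner products of these vectors do not depend on $g$. The operators $a(\tau)$ map normalized discs to normalized discs. Thus $\mathcal H^{\rm vac}$, with its grading, is the same as for $g=0$. ∎

## 6. Holomorphic states

### 6.1. The kernel of the screening operators

Let $\alpha$ be one of the vectors of Section 2.2. Then $\Lambda\cup(\Lambda+\alpha)$ is an even lattice. The field $C_\alpha$ acts on $V_\Lambda$ as it does in the vertex algebra of this lattice, because the action is determined by skew-symmetry. We denote its zero mode by $(C_\alpha)_0$.

**Proposition 6.1.** *The joint kernel of the operators $(C_\alpha)_0$ on $V_\Lambda$ is contained in the Virasoro vertex algebra $L(10,0)$.*

*Proof.* Let $v$ be in the kernel. For a suitable $t$, the operator $\exp t(C_\alpha)_0$ is a Weyl element of the $\mathrm{SL}_2$ attached to $\alpha$. It fixes $v$, and it acts on momenta and on the Heisenberg algebra by the reflection $r_\alpha$.

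If $\alpha$ and $\alpha'$ belong to different sets $T_a$, then $(\alpha,\alpha')=\pm\frac12$. So $r_\alpha r_{\alpha'}$ is a rotation by an angle with cosine $-\frac78$, and has infinite order. These pairs form a connected graph, and the vectors $\alpha$ span $\mathbb R^{10}$. Hence the closure of the reflection group contains $\mathrm{SO}(10)$.

The momenta occurring in $v$ form a finite invariant set, so they are all zero. Thus $v$ is an $\mathrm{SO}(10)$-invariant vector of the Heisenberg algebra. The zero modes of $e^\alpha$ and $e^{-\alpha}$ now kill $v$ separately.

Choose orthonormal currents $x_1,\dots,x_{10}$ with $x_1$ along $\alpha$. The $\mathrm{SL}_2$-invariants of $V$ form the Virasoro algebra $L(1,0)$ [DG]. So $v$ lies in the subalgebra generated by $:\!x_1^2\!:$ and $x_2,\dots,x_{10}$.

Let $f$ be the part of $v$ of highest degree in the commuting variables $x_i^{(k)}=\partial^kx_i$. Put $y=\sum_ix_i^2$. The polynomials $y^{(k)}$ and $x_i^{(k)}$, with $i\ge2$, are algebraically independent, and they are the leading terms of generators of this subalgebra. Hence $f$ is an $\mathrm{SO}(10)$-invariant polynomial in these variables.

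We claim that any such $f$ is a polynomial in the $y^{(k)}$ alone. We use induction on the highest order $n$ of a derivative in $f$. The case $n=0$ is clear.

For $n\ge1$, let $w$ be the gradient of $f$ with respect to the vector $x^{(n)}$. Computing partial derivatives in the variables $y^{(k)},x_i^{(k)}$, we have
$$w_1=2x_1\frac{\partial f}{\partial y^{(n)}},\qquad w_i=2x_i\frac{\partial f}{\partial y^{(n)}}+\frac{\partial f}{\partial x_i^{(n)}}\quad(i\ge2).$$
Thus $w_1=0$ whenever $x_1=0$. By invariance, $w$ is orthogonal to every real vector orthogonal to $x$. So $w$ is parallel to $x$, and $\partial f/\partial x_i^{(n)}=0$ for $i\ge2$. Therefore $f$ is a polynomial in $y^{(n)}$ whose coefficients are invariant and of lower order. The claim follows.

So there is an element of $L(10,0)$ with leading term $f$. It is $\mathrm{SO}(10)$-invariant and lies in the same subalgebra as $v$. Subtract it, and use induction on the degree. ∎

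### 6.2. Analytic dependence of multiplicities

**Lemma 6.2.** *Let $a(\lambda)$ be positive trace class operators, indexed by an interval. Suppose that the functions $\operatorname{tr}a(\lambda)^k$, for $k\ge1$, extend holomorphically to a fixed complex neighborhood, where they are bounded by $C^k$. Then the multiplicity of a given eigenvalue $x>0$ is constant outside a discrete set.*

*Proof.* The measures $\sum_ix_i\delta_{x_i}$ formed from the eigenvalues have continuous moments. Hence, for $\lambda$ near a given point, the spectra lie in a fixed union of three disjoint compact intervals, where the middle one is a small neighborhood of $x$.

Consider the function equal to $y^{m-1}$ on the middle interval and to $0$ on the others. By the Bernstein–Walsh theorem, it is approximated there by polynomials $p_k$ of degree $k$, with error $O(\vartheta^k)$ for some $\vartheta<1$. Their coefficients grow at most exponentially.

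The successive differences of $\operatorname{tr}a\,p_k(a)$ are $O(\vartheta^k)$ on a real interval, and grow at most exponentially on the complex neighborhood. By the two-constants theorem, the sequence converges on a smaller complex neighborhood.

Thus the power sums of the eigenvalues near $x$ are real analytic, and so is their characteristic polynomial. Its order of vanishing at $x$ is constant outside a discrete set. The assertion follows by connectedness. ∎

### 6.3. Proof of purity

**Theorem 6.3.** *Let $\varphi\in\mathfrak M_{\mathbb R}$ be as in Lemma 2.1 (4). For all but countably many small real $\lambda$, the holomorphic states of $F_{\lambda\varphi}$ lie in $\mathcal H^{\rm vac}$.*

*Proof.* Fix an integer $s\ge1$ and an integer $M>2s$. Put $a=a(i)$, and let $\Pi$ be the projection onto the states with $P\equiv s$ modulo $M$.

*Step 1: the generic multiplicity.* The trace of $a^k\Pi$ is a linear combination of the traces of $a^{k-1}a(i+m/M)$. Each of these is the amplitude of a torus with $O(k)$ cells of level $j_0$, divided by $k$ nonvanishing normalization factors. The constant $C_\Sigma$ of these tori grows at most exponentially in $k$. By Theorem 4.4 (1), Lemma 6.2 applies to $a\Pi$.

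So the eigenvalue $e^{-2\pi s}$ of $a\Pi$ has a constant multiplicity $\mu_s$ outside a discrete set of $\lambda$. Its eigenspace contains the holomorphic states of weight $s$, and equals $(V_\Lambda)_s$ at $\lambda=0$. By Theorem 5.4, it suffices to prove that $\mu_s\le\dim L(10,0)_s$.

*Step 2: the second order term.* For $v\in(V_\Lambda)_s$ or $v=\mathbf 1$, take a disc with $v$ inserted at the center, and tile only a flat collar of length one. The construction of Section 5.2 gives a vector $Iv\in\mathcal H$. Normalize $I$ to be isometric at $\lambda=0$, and set
$$r_k(v)=\frac{\langle Iv,a^kIv\rangle}{\langle I\mathbf 1,a^kI\mathbf 1\rangle},\qquad\gamma(v)=\sum_\mu\|(C_\mu)_0v\|^2 .$$
We claim that, for $\|v\|=1$,
$$r_k(v)=e^{-2\pi ks}\Big(1-\lambda^2\big(2\pi^3k\,\gamma(v)+O(1)\big)+O_k(\lambda^3)\Big),\tag{6.1}$$
where the term $O(1)$ is bounded uniformly in $k$.

By Theorem 4.4 (2), we may compute with $S$ on a cylinder. Use a coordinate $w$ of period $2\pi i$, in which the perturbed region has length $T=2\pi(k+2)$. Fields in $\mathfrak M$ have zero matrix elements between holomorphic states. So there is no term of first order, and neither the choice of $T_2$ nor the quadratic term of $g_\varphi$ affects the ratio at second order. The coefficient of $\lambda^2$ inside the bracket is the principal value
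$$\pi\int_{|\operatorname{Re}w|<T}\big(T-|\operatorname{Re}w|\big)\,\frac{\Phi(w)}{4\sinh^2(\bar w/2)}\,d^2w,$$
where
$$\Phi(w)=\sum_\mu\big(\langle v|C_\mu^*(w)C_\mu(0)|v\rangle-\langle\mathbf 1|C_\mu^*(w)C_\mu(0)|\mathbf 1\rangle\big).$$

The double pole of $\Phi$ at $w=0$ cancels. The residue would come from an invariant holomorphic current, and there is none. Hence $\Phi$ is a Laurent polynomial in $e^w$. Its constant term is $\gamma(v)$.

We have $1/(4\sinh^2(\bar w/2))=-\frac12\bar\partial\coth(\bar w/2)$. By Stokes' theorem, the principal value of $\Phi/(4\sinh^2(\bar w/2))$ over the whole cylinder is $-\pi\gamma(v)$. The small circle around $0$ contributes nothing. After integration in $\operatorname{Im}w$, the integrand decays exponentially. So the coefficient equals $-\pi^2T\gamma(v)+O(1)$, which proves (6.1).

*Step 3: conclusion.* For small $\lambda$, let $\Pi_\lambda$ be the spectral projection of $a\Pi$ for a small interval around $e^{-2\pi s}$. It has rank $\dim(V_\Lambda)_s$. The functions
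$$\|(1-\Pi)Iv\|^2,\qquad\|(a-e^{-2\pi s})Iv\|^2$$
are analytic and nonnegative, and they vanish at $\lambda=0$. So they are $O(\lambda^2)$. Hence $\|(1-\Pi_\lambda)Iv\|^2=O(\lambda^2)$, and $\Pi_\lambda I$ maps $(V_\Lambda)_s$ isomorphically onto the range of $\Pi_\lambda$.

Suppose that $\|v\|=1$ and that $\Pi_\lambda Iv$ is an eigenvector with eigenvalue $e^{-2\pi s}$. Since $0\le a\le1$, we have
$$r_k(v)\ge e^{-2\pi ks}\,\frac{\|\Pi_\lambda Iv\|^2}{\|I\mathbf 1\|^2}\ge e^{-2\pi ks}(1-C\lambda^2),$$
with $C$ independent of $k$.

Let $\lambda\to0$ through values of generic multiplicity. The $\mu_s$-dimensional spaces spanned by such vectors $v$ have a limit along a subsequence. By (6.1), $k\gamma(v)$ is bounded in $k$ for each $v$ in this limit. So $\gamma$ vanishes on it. By Lemma 2.1 (4) and Proposition 6.1, the limit is contained in $L(10,0)_s$. Thus $\mu_s\le\dim L(10,0)_s$.

The union over $s$ of the exceptional discrete sets is countable. ∎

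Theorems 5.4 and 6.3 prove Main Theorem 2. Main Theorem 1 follows, since $L(10,0)$ has the graded dimension $\prod_{n\ge2}(1-q^n)^{-1}$.

## References

[AB] A. Antunes and C. Behan, *Coupled minimal conformal field theory models revisited*, Phys. Rev. Lett. 130 (2023), 071602; part II, arXiv:2412.21107.

[ABMNV] L. Alvarez-Gaumé, J.-B. Bost, G. Moore, P. Nelson and C. Vafa, *Bosonization on higher genus Riemann surfaces*, Comm. Math. Phys. 112 (1987).

[BF] R. Brunetti and K. Fredenhagen, *Microlocal analysis and interacting quantum field theories: renormalization on physical backgrounds*, Comm. Math. Phys. 208 (2000).

[BFM] G. Benfatto, P. Falco and V. Mastropietro, *Functional integral construction of the massive Thirring model: verification of axioms and massless limit*, Comm. Math. Phys. 273 (2007).

[BMP] M. Bertolini, I. Melnikov and M. R. Plesser, *Accidents in (0,2) Landau–Ginzburg theories*, JHEP (2014).

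[Br] D. Brydges, *Lectures on the renormalisation group*, IAS/Park City Math. Ser. 16 (2009).

[BY] D. Brydges and H.-T. Yau, *Grad φ perturbations of massless Gaussian fields*, Comm. Math. Phys. 129 (1990).

[DG] C. Dong and R. Griess, *Rank one lattice type vertex operator algebras and their automorphism groups*, J. Algebra 208 (1998).

[DVV] R. Dijkgraaf, E. Verlinde and H. Verlinde, *c = 1 conformal field theories on Riemann surfaces*, Comm. Math. Phys. 115 (1988).

[EG] H. Epstein and V. Glaser, *The role of locality in perturbation theory*, Ann. Inst. H. Poincaré A 19 (1973).

[EL] L. Eberhardt and N. Levine, *Classification of c = 1 CFTs*, arXiv:2609.16111.

[Fa] P. Falco, *Kosterlitz–Thouless transition line for the two dimensional Coulomb gas*, Comm. Math. Phys. 312 (2012).

[FGK] S. Fredenhagen, M. Gaberdiel and C. Keller, *Symmetries of perturbed conformal field theories*, arXiv:0707.2511.

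[GKSTW] D. Green, Z. Komargodski, N. Seiberg, Y. Tachikawa and B. Wecht, *Exactly marginal deformations and global symmetries*, JHEP (2010).

[GPZ] M. Gaberdiel, C. Peng and I. Zadeh, *Higgsing the stringy higher spin symmetry*, arXiv:1506.02045.

[GTVW] M. Gaberdiel, A. Taormina, R. Volpato and K. Wendland, *A K3 sigma model with $\mathbb Z_2^8:\mathbb M_{20}$ symmetry*, JHEP (2014).

[HM] J. Harvey and G. Moore, *Moonshine, superconformal symmetry, and quantum error correction*, JHEP (2020).

[HY] P.-X. Hao and Z.-F. Yu, *Chiral primary growth and Virasoro symmetry in two dimensions*, arXiv:2612.50935.

[Kr] I. Kriz, *On spin and modularity in conformal field theory*, Ann. Sci. École Norm. Sup. 36 (2003).

[KV] S. Kachru and C. Vafa, *Exact results for N = 2 compactifications of heterotic strings*, Nucl. Phys. B 450 (1995).

[M1] Y. Moriwaki, *Code conformal field theory and framed algebra*, arXiv:2104.10094.

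[M2] Y. Moriwaki, *Two-dimensional conformal field theory, full vertex algebra and current-current deformation*, Adv. Math. 427 (2023).

[Ma] D. Mazáč, *Conformal field theory from automorphic forms on a quantum group*, arXiv:2611.06907.

[MZ] D. Mazáč and Z. Zheng, *1d bootstrap is all you need*, arXiv:2612.41365.

[NST] N. Nikolov, R. Stora and I. Todorov, *Renormalization of massless Feynman amplitudes in configuration space*, Rev. Math. Phys. 26 (2014).

[Os] H. Osborn, *Weyl consistency conditions and a local renormalisation group equation for general renormalisable field theories*, Nucl. Phys. B 363 (1991).

[Po] H. Posthuma, *The Heisenberg group and conformal field theory*, Q. J. Math. 63 (2012).

[Se] G. Segal, *The definition of conformal field theory*, London Math. Soc. Lecture Note Ser. 308 (2004).
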